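# Weakly Attenuated Modes and Analytic Hypoellipticity on Tubes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which sub-Laplacians of tube type are analytic hypoelliptic. We regard their exponential solutions as attenuated waves and use singular values to control a determinant that vanishes at the complex wave vectors. The operator turns out to be analytic hypoelliptic exactly when its characteristic manifold is symplectic. Otherwise, it is not Gevrey hypoelliptic of any order below two. This proves Treves' curve conjecture for this class in all dimensions. The same argument proves the conjecture of Helffer, Robert and Wang that the pencil $-\Delta+(P-\lambda)^2$ has infinitely many eigenvalues in every dimension, and gives the exact order of their counting function.

## 1. Introduction

The sub-Laplacian $-\partial_x^2-(\partial_y-x\partial_t)^2$ of the Heisenberg group is *analytic hypoelliptic*: a distribution is real analytic wherever its image is. If the coefficient $x$ is replaced by $x^m$ with $m\ge2$, the operator is still hypoelliptic in the smooth sense, but it has non-analytic solutions, see [Hel82, PR80, HH91, Chr91, Chr93].

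Our subject is the general *sub-Laplacian of tube type*
$$H=-\Delta_x-\sum_{l=1}^k\big(b_l(x)\cdot\nabla_z\big)^2,\qquad (x,z)\in U\times\mathbb R^N. \tag{1.1}$$
Here $U\subset\mathbb R^n$ is open, $n,k\ge1$, and $b_1,\dots,b_k:U\to\mathbb R^N$ are real analytic and linearly independent at every point. This class contains the sub-Laplacians of all real analytic tube hypersurfaces in $\mathbb C^{n+1}$.

A sum of squares of pointwise linearly independent analytic vector fields is analytic hypoelliptic wherever its characteristic manifold $\Sigma$ is symplectic, see [Tre78, Tar80, Mét81]. Treves conjectured in [Tre78] that analytic hypoellipticity fails if $\Sigma$ contains a curve that is symplectically orthogonal to $\Sigma$. Métivier [Mét80] treated the case in which the symplectic form degenerates with constant rank. When it degenerates only on a thin set, the results known to us concern three variables, see [Chr94], or special models. A related question for the Bergman kernel of tubes is studied in [FH01].

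The known arguments for thin degeneracies rely on eigenvalues of operator pencils such as
$$L(\lambda)=-\Delta+(P(x)-\lambda)^2\quad\text{on }L^2(\mathbb R^n), \tag{1.2}$$
where $P$ is a real elliptic polynomial of degree $m\ge2$. Eigenvalues were found for $n=1$ in [PR80, Chr93], for $n\le3$ under restrictions on $m$ in [CHL04], and for even $n$ in [HRW04]. Helffer, Robert and Wang conjectured that they exist in every dimension. For odd $n$, the leading term of the trace formula used in [HRW04] vanishes, and [AR10] reaches further odd dimensions only under additional assumptions. To our knowledge, the conjecture has remained open.

We prove that the operator (1.1) is analytic hypoelliptic if and only if $\Sigma$ is symplectic, and that otherwise it fails to be Gevrey hypoelliptic of every order $s<2$ (Theorem 5.5). We also prove that, for every $n$, the pencil (1.2) has of the order of $r^{n(m+1)/m}$ eigenvalues of modulus less than $r$ (Theorem 5.1). The translation invariance in $z$ is essential, and we make no claim about Treves' conjecture for general sums of squares.

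The approach has parallels in the study of attenuated waves by Elbau, Scherzer and Shi [ESS17]. They show that a wave number with $\operatorname{Im}\kappa(\omega)\ge\kappa_0|\omega|^\beta$ produces Gevrey bounds on the kernel of the imaging operator. For weak attenuation, they carry singular value estimates over from a medium with constant attenuation by Ky Fan's inequalities. Our first step resembles the first mechanism in reverse: Gevrey regularity forces the modes of $H$ to be strongly attenuated. An estimate similar to the second bounds a determinant whose zeros are the modes, and this lets us find modes with too little attenuation.

Two ideas are borrowed. Christ [Chr93] detected the zeros of a one-dimensional Wronskian from its growth on the real axis. The principle that absence of zeros makes a limiting free energy analytic is that of Yang and Lee [YL52]. The new step is to evaluate the determinant at real parameters inside the characteristic set. There the operator is not semiclassically elliptic, but it is still positive, and the limit has a singularity in odd and even dimensions alike.

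## 2. The Reduced Equation

Let $b(x)$ be the $k\times N$ matrix with rows $b_l(x)$. For $w\in\mathbb C^k$ we write $w^2=\sum_lw_l^2$. A function $e^{i\zeta\cdot z}v(x)$ with $\zeta\in\mathbb C^N$ is annihilated by $H$ if and only if
$$-\Delta v+(b(x)\zeta)^2v=0. \tag{2.1}$$
We call such a function a *mode* with frequency $|\zeta|$ and attenuation $|\operatorname{Im}\zeta|$. Throughout, $\Omega\subset U\times\mathbb R^N$ is open.

**2.1. The Characteristic Manifold.** The characteristic manifold of $H$ is
$$\Sigma=\{(x,z;\xi,\zeta)\mid \xi=0,\ b(x)\zeta=0,\ \zeta\in\mathbb R^N\setminus\{0\}\}.$$
Fix a point $(x_0,z_0;0,\zeta_0)\in\Sigma$. For $x$ near $x_0$ we set
$$R=b(x_0)^T\big(b(x_0)b(x_0)^T\big)^{-1},\qquad A(x)=b(x)R,\qquad \Phi(x)=-A(x)^{-1}b(x)\zeta_0 .$$
Then $A(x_0)=I$, $\Phi(x_0)=0$, and
$$b(x)(\zeta_0+R\eta)=A(x)(\eta-\Phi(x))\quad\text{for all }\eta\in\mathbb C^k. \tag{2.2}$$

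**Lemma 2.1.** *The manifold $\Sigma$ is symplectic at this point if and only if $k=n$ and $\Phi'(x_0)$ is invertible.*

*Proof.* The $n+k$ functions $\xi_j$ and $b_l(x)\cdot\zeta$ define $\Sigma$ and have independent differentials. So $\Sigma$ is symplectic exactly where their matrix of Poisson brackets is invertible. The only brackets that can be non-zero are $\{\xi_j,b_l\cdot\zeta\}=\partial_{x_j}b_l\cdot\zeta$. At our point, these are the entries of the $k\times n$ matrix $-\Phi'(x_0)$. ∎

This leaves two kinds of degeneracy.

**Lemma 2.2.** *Suppose that $\Sigma$ is not symplectic at some point over $\Omega$. Then there is a point of $\Sigma$ over $\Omega$ at which one of the following holds.*

1. *The zero $x_0$ of $\Phi$ is not isolated.*
2. *The zero $x_0$ is isolated, and for every small cube $Q$ centred at $x_0$ there is $c>0$ such that, for small $\delta$,*
$$\varrho(\delta):=|\{x\in Q\mid|\Phi(x)|\le\delta\}|\ge c\,\delta^{k-1/2}.$$

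*Proof.* We start from a non-symplectic point.

Let $k<n$. We pick $x_1$ close to $x_0$ such that $\Phi'$ has constant rank near $x_1$. The level set of $\Phi$ through $x_1$ is then locally a manifold of positive dimension. By (2.2), $b(x)\zeta_1$ vanishes on it for $\zeta_1=\zeta_0+R\Phi(x_1)\neq0$. So the first case occurs at $(x_1,z_0;0,\zeta_1)$.

For $k\ge n$, it suffices to prove the volume bound at the original point. If $k>n$, the set contains a ball of radius $c\delta$. If $k=n$, then $\Phi'(x_0)$ has a null vector by Lemma 2.1. The set then contains a box with side $c\sqrt\delta$ in that direction and $c\delta$ in the others. ∎

**2.2. Attenuation of the Modes.** For $s\ge1$, the Gevrey class $G^s$ consists of the functions with $|\partial^\alpha u|\le C^{|\alpha|+1}(\alpha!)^s$ on each compact set. We call $H$ *$G^s$-hypoelliptic in $\Omega$* if, on every open subset of $\Omega$, $Hu\in G^s$ implies $u\in G^s$. The case $s=1$ is analytic hypoellipticity.

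The following classical Baire argument turns regularity into attenuation.

**Lemma 2.3.** *Let $H$ be $G^s$-hypoelliptic in $\Omega$. Let $Q$ be a cube whose concentric double satisfies $\overline{2Q}\times\{z_0\}\subset\Omega$. Then there are $C,c>0$ such that, for all $\zeta\in\mathbb C^N$, every solution $v\in L^2(2Q)$ of (2.1) satisfies*
$$\|v\|_{L^2(Q)}\le C\exp\big(C|\operatorname{Im}\zeta|-c|\zeta|^{1/s}\big)\|v\|_{L^2(2Q)}. \tag{2.3}$$

*Proof.* We may assume $z_0=0$. Choose a ball $Z$ around $0$ with $2Q\times2Z\subset\Omega$. The solutions of $Hu=0$ in $L^2(2Q\times2Z)$ form a Hilbert space. By hypothesis, it is the union over $M\in\mathbb N$ of the closed, convex, symmetric sets defined by
$$\|\partial_{z_i}^qu\|_{L^2(Q\times Z)}\le M^{q+1}(q!)^s\quad\text{for all }i,q.$$
One of these sets contains a ball around the origin. Hence $\|\partial_{z_i}^qu\|_{L^2(Q\times Z)}\le CM^q(q!)^s\|u\|$ for all solutions $u$.

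We insert $u=e^{i\zeta\cdot z}v$ and choose $i$ with $|\zeta_i|\ge|\zeta|/\sqrt N$. This gives
$$\|v\|_{L^2(Q)}\le Ce^{C|\operatorname{Im}\zeta|}\big(Mq^s/|\zeta_i|\big)^q\|v\|_{L^2(2Q)}.$$
The choice $q=\lfloor e^{-1}(|\zeta_i|/M)^{1/s}\rfloor$ yields (2.3). ∎

Modes that keep a fixed share of their norm in $Q$ therefore obey $|\operatorname{Im}\zeta|\ge c|\zeta|^{1/s}-C$. This is the strong attenuation condition of [ESS17] with exponent $1/s$.

## 3. Examples of Tube Operators

Table 1 lists three models. In each of them, the vector fields are $\partial_{x_1},\dots,\partial_{x_n}$ together with those shown, and the last column follows from Lemma 2.1.

| Model | Further vector fields | $\Sigma$ is symplectic at all points over $x$ |
|---|---|---|
| Tube hypersurface $\operatorname{Im}w=\phi(x)$ | $\partial_{y_l}-\partial_l\phi(x)\,\partial_t$, $l\le n$ | iff $\det\phi''(x)\ne0$ |
| Homogeneous model | $\partial_{y_l}-P_l(x)\,\partial_t$, $l\le k$ | iff $k=n$ and $\det P'(x)\neq0$ |
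| Engel group, $n=1$ | $\partial_y+x\partial_{t_1}+x^2\partial_{t_2}$ | for no $x$ |

*Table 1. Operators of the form (1.1).*

A typical case of interest is the tube with $\phi(x)=|x|^4+x_1^4$ and $n\ge2$. Its Levi form degenerates only over $x=0$. Thus $\Sigma$ is symplectic on a dense open set, and there is no rotational symmetry that would reduce (2.1) to an ordinary differential equation.

## 4. The Determinant of the Reduced Operator

After rescaling, both (1.2) and (2.1) take the following form.

**Definition 4.1.** An *admissible sequence* consists of numbers $\tau_j\to\infty$, sets $E_j\subset\mathbb R^n$, and measurable, locally bounded maps $\Phi_j:\mathbb R^n\to\mathbb R^k$ and $A_j:\mathbb R^n\to GL(k,\mathbb R)$. We require the following, with constants independent of $j$.

1. The set $E_j$ is a non-empty union of cubes from a grid of side length $\ell$. It lies in the ball of radius $\tau_j^q$ around $0$.
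2. The map $\Phi_j$ is uniformly bounded and uniformly Lipschitz on $E_j$, and $|\Phi_j|\ge\frac12$ outside $E_j$.
3. The matrices $A_j$ and $A_j^{-1}$ are uniformly bounded, and $\sup_{E_j}|A_j-I|\to0$.
4. The images under $\Phi_j$ of the normalised Lebesgue measures on $E_j$ converge weakly to a measure $\nu$.

The associated operators are
$$-\Delta+\tau_j^2V_j(x,\eta),\qquad V_j(x,\eta)=\big(A_j(x)(\eta-\Phi_j(x))\big)^2,\qquad\eta\in\mathbb C^k. \tag{4.1}$$

We mostly omit the index $j$, assume $\tau\ge2$, and write $\Lambda=|E|\tau^n$. The constants below do not depend on $j$.

We have $\operatorname{Re}V=|A(\operatorname{Re}\eta-\Phi)|^2-|A\operatorname{Im}\eta|^2\ge c|\Phi|^2-C|\eta|^2$. Hence there is $\varepsilon_0>0$ such that
$$|V|\le C(1+|\Phi|^2),\qquad \operatorname{Re}V+\chi_E\ge c(1+|\Phi|^2)\qquad\text{for }|\eta|<\varepsilon_0. \tag{4.2}$$

Let $\mathcal D\subset H^1(\mathbb R^n)$ be the Hilbert space with the norm
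$$\|v\|_{\mathcal D}^2=\int|\nabla v|^2+\tau^2(1+|\Phi|^2)|v|^2\,dx .$$
Let $M(\eta)$ be the operator on $\mathcal D$ that represents the form $\int|\nabla v|^2+\tau^2(V+\chi_E)|v|^2\,dx$. By (4.2) and the Lax–Milgram lemma, $M(\eta)^{-1}$ is holomorphic and uniformly bounded for $|\eta|<\varepsilon_0$. We define
$$T:\mathcal D\to L^2(E),\quad Tv=\tau v|_E,\qquad K(\eta)=TM(\eta)^{-1}T^* .$$
Then $M(\eta)-T^*T$ represents the form of (4.1).

We fix an integer $p>(n+k)/2$ and estimate the singular values $s_i(K)$ by comparison with the constant attenuation operator $-\Delta+\tau^2$.

**Lemma 4.2.** *For $|\eta|<\varepsilon_0$, we have $\sum_is_i(K(\eta))^p\le C\Lambda$.*

*Proof.* Let $\mu_1\le\mu_2\le\dots$ be the eigenvalues of the direct sum of the Neumann Laplacians on the cubes of $E$. They satisfy
$$\#\{i\mid\mu_i<\tau^2a\}\le C|E|(1+\tau^na^{n/2})\quad\text{for all }a>0. \tag{4.3}$$
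Since $\|v\|_{\mathcal D}^2\ge\int_E|\nabla v|^2+\tau^2|v|^2\,dx$, the min-max principle gives $s_i(T)^2\le(1+\mu_i/\tau^2)^{-1}$. Ky Fan's inequality for products, see [GK69, Chapter II.2], yields
$$s_{2i-1}(K)\le\|M^{-1}\|\,s_i(T)^2\le C(1+\mu_i/\tau^2)^{-1}.$$
Summing the $p$th powers with (4.3) and using $p>n/2$, we obtain the claim. ∎

We can therefore form the regularised determinant $D(\eta)=\det_p(I-K(\eta))$. It is holomorphic, vanishes exactly where $I-K$ is not invertible, and satisfies $\log|D|\le C_p\sum_is_i(K)^p$, see [Sim05, Chapter 9]. In particular,
$$\log|D(\eta)|\le C\Lambda\quad\text{for }|\eta|<\varepsilon_0. \tag{4.4}$$

**Lemma 4.3.** *We have $D(\eta)=0$ if and only if the operator (4.1) annihilates some non-zero $v\in\mathcal D$. Every such $v$ satisfies*
$$\|v\|_{L^2(\mathbb R^n)}\le C\|v\|_{L^2(E)}. \tag{4.5}$$
*For $k=1$, the order of the zero is the algebraic multiplicity of $\eta$ as an eigenvalue of the pencil (4.1).*

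*Proof.* We write $M-T^*T=M(I-\tilde K)$ with $\tilde K=M^{-1}T^*T$. The operators $K$ and $\tilde K$ have the same non-zero eigenvalues, which gives the first statement. For a null vector, (4.2) implies $c\|v\|_{\mathcal D}^2\le\operatorname{Re}\langle Mv,v\rangle=\|Tv\|^2$, and hence (4.5).

For $k=1$, we have $D'/D=-\operatorname{tr}\big((I-\tilde K)^{-1}\tilde K^{p-1}\tilde K'\big)$. Omitting the factor $\tilde K^{p-1}$ changes the operator under the trace only by a holomorphic term. So the residue of $D'/D$ is the logarithmic residue of $I-\tilde K$, which equals the algebraic multiplicity by [GS71]. ∎

For real $\eta$, the operator (4.1) is positive, and we can compute the determinant to leading order. We put
$$f(a)=\sum_{i\ge p}\frac1{i(1+a)^i},\qquad G(\eta)=\frac1{(2\pi)^n}\int_{\mathbb R^n}f(|\xi|^2+|\eta|^2)\,d\xi, \tag{4.6}$$
and note that $-f'(a)=a^{-1}(1+a)^{-p}$.

**Proposition 4.4.** *For every $\eta\in\mathbb R^k$ with $|\eta|<\varepsilon_0$, we have $D_j(\eta)>0$ and*
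$$\lim_{j\to\infty}\Lambda_j^{-1}\log D_j(\eta)=-(G*\nu)(\eta).$$

*Proof.* The operator $K(\eta)$ is non-negative. We write its positive eigenvalues as $(1+a_i)^{-1}$ and set $\mathcal N(a)=\#\{i\mid a_i<a\}$. By the min-max principle, $\mathcal N(a)$ is the largest dimension of a subspace of $\mathcal D$ on whose non-zero elements
$$\int_{\mathbb R^n}|\nabla v|^2+\tau^2V|v|^2\,dx<\tau^2a\int_E|v|^2\,dx. \tag{4.7}$$

- We first bound the $a_i$ from below. Let $\rho=\tau^q$, so that $E$ lies in the ball $B_\rho$. Poincaré's inequality gives
$$\|v\|^2_{L^2(B_\rho)}\le C\rho^2\|\nabla v\|^2_{L^2(B_{2\rho})}+C\|v\|^2_{L^2(B_{2\rho}\setminus B_\rho)}.$$
Since $V\ge0$ everywhere and $V\ge c$ outside $E$, it follows that $a_i\ge a_*:=c\tau^{-2-2q}$. Consequently $D(\eta)>0$ and
$$-\log D(\eta)=\sum_if(a_i)=\int_{a_*}^\infty\frac{\mathcal N(a)}{a(1+a)^p}\,da. \tag{4.8}$$

- Next we fix $a>0$ and divide every cube of $E$ into subcubes $Q'$ of side $\ell/J$. Since $V\ge0$, Dirichlet–Neumann bracketing in (4.7) gives
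$$\sum_{Q'}N^{\mathrm D}_{Q'}\big(\tau^2(a-\sup_{Q'}V)\big)\le\mathcal N(a)\le\sum_{Q'}N^{\mathrm N}_{Q'}\big(\tau^2(a-\inf_{Q'}V)\big),$$
where $N^{\mathrm D}_{Q'}$ and $N^{\mathrm N}_{Q'}$ count the Dirichlet and Neumann eigenvalues of $-\Delta$ below the given value. By Definition 4.1, the values of $V$ on $Q'$ differ from $|\eta-\Phi(x)|^2$, for any $x\in Q'$, by at most $C/J+o(1)$. All subcubes are congruent, so Weyl's law applies to them uniformly. Letting $j\to\infty$ and then $J\to\infty$, we find
$$\frac{\mathcal N(a)}{\Lambda}\to\frac1{(2\pi)^n}\int\big|\{\xi\in\mathbb R^n\mid|\xi|^2+|\eta-\varphi|^2<a\}\big|\,d\nu(\varphi). \tag{4.9}$$

- Finally, $\mathcal N(a)$ is at most the left-hand side of (4.3). The range $a\le\tau^{-2}$ therefore contributes only $O(|E|\log\tau)=o(\Lambda)$ to (4.8). For $a\ge\tau^{-2}$, we have $\mathcal N(a)\le C\Lambda a^{n/2}$, and $a^{n/2-1}(1+a)^{-p}$ is integrable. So we may insert (4.9) into (4.8) by dominated convergence. Integrating first in $a$ gives $(G*\nu)(\eta)$. ∎

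A singularity of $\nu$ now forces the determinant to vanish.

**Proposition 4.5.** *Suppose that $\nu$ has no smooth density in any neighbourhood of $0$, and let $0<\varepsilon<\varepsilon_0$. Then $D_j$ has a zero with $|\eta|<\varepsilon$ for all large $j$. If $k=1$, there are $c,C>0$ such that the number of these zeros lies between $c\Lambda_j$ and $C\Lambda_j$ for all large $j$.*

*Proof.* By Lemma B.1, the function $G*\nu$ is continuous, but not smooth in any neighbourhood of $0$. In view of (4.4) and Proposition 4.4, Lemma A.1 applies. ∎

## 5. Existence of Weakly Attenuated Modes

We apply Proposition 4.5 at large scales to polynomial pencils, and then at small scales to the operator $H$.

**5.1. Polynomial Pencils.** Let $P:\mathbb R^n\to\mathbb R^k$ be a polynomial map of degree $m$. We call it *elliptic* if its homogeneous part $P_m$ of degree $m$ vanishes only at the origin. A point $\lambda\in\mathbb C^k$ is an *eigenvalue* of $L(\lambda)=-\Delta+(P-\lambda)^2$ if $L(\lambda)v=0$ for some non-zero $v\in H^1(\mathbb R^n)$ with $|P|v\in L^2(\mathbb R^n)$.

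**Theorem 5.1.** *Let $P$ be elliptic of degree $m\ge2$, and suppose that $k=1$ or $n<mk$. Then $L$ has an eigenvalue.*

*If $k=1$, it has infinitely many. The number $N_P(r)$ of eigenvalues with $|\lambda|<r$, counted with algebraic multiplicity, satisfies*
$$c\,r^{n(m+1)/m}\le N_P(r)\le C\,r^{n(m+1)/m}$$
*for some $c,C>0$ and all large $r$.*

*Proof.* Let $r_j\to\infty$ be arbitrary. We replace $x$ by $r_j^{1/m}x$ and $\lambda$ by $r_j\eta$. This turns $r_j^{2/m}L(\lambda)$ into the operator (4.1) with
$$\tau_j=r_j^{(m+1)/m},\qquad A_j=I,\qquad\Phi_j(x)=r_j^{-1}P(r_j^{1/m}x).$$
The maps $\Phi_j$ converge to $P_m$ in $C^1$ on bounded sets. By ellipticity, $|\Phi_j|\ge\frac12$ outside a fixed large cube $E$ centred at $0$. The sequence is thus admissible, and $\nu$ is the image under $P_m$ of the normalised Lebesgue measure on $E$. By homogeneity,
$$\nu(\{|\varphi|\le\delta\})=c\,\delta^{n/m}\quad\text{for small }\delta, \tag{5.1}$$
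with $c>0$.

If $n<mk$, then (5.1) rules out a bounded density near $0$. In the remaining case, $k=1$ and $n\ge2$. Then $P_m$ has constant sign on the sphere, so $\nu$ is supported on a half-line. A smooth density would vanish to infinite order at $0$, which again contradicts (5.1).

Proposition 4.5 and Lemma 4.3 now provide an eigenvalue. For $k=1$, they show that $N_P(\varepsilon r_j)$ is comparable to $\tau_j^n=r_j^{n(m+1)/m}$. As the sequence $(r_j)$ was arbitrary, the bounds hold for all large $r$. Every multiplicity is finite, so there are infinitely many eigenvalues. ∎

For homogeneous $P$, this determines the exact Gevrey order.

**Corollary 5.2.** *Let $P$ be as in Theorem 5.1 and homogeneous. Then*
$$H=-\Delta_x-\sum_{l=1}^k(\partial_{y_l}-P_l(x)\partial_t)^2$$
*is $G^s$-hypoelliptic in a neighbourhood of the origin if and only if $s\ge m+1$.*

*Proof.* The vector fields and their commutators of length at most $m+1$ span the tangent space. For analytic vector fields, this implies $G^s$-hypoellipticity for $s\ge m+1$, by the theorem of Derridj and Zuily [DZ73].

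Conversely, let $L(\lambda)v=0$ as in Theorem 5.1. Then $v(\omega^{1/(m+1)}x)$ solves (2.1) with $\zeta=(\omega^{1/(m+1)}\lambda,\omega)$. Its norm concentrates at the origin as $\omega\to\infty$. So (2.3) gives $c\,\omega^{1/s}\le C\omega^{1/(m+1)}+C$, which requires $s\ge m+1$. ∎

For instance, the sub-Laplacian of the tube with $\phi(x)=|x|^4+x_1^4$ has the exact Gevrey order $4$ in every dimension.

**5.2. Tube Operators.** We go through the two cases of Lemma 2.2 and take $x_0=0$. The first case is a variant of the example of Baouendi and Goulaouic [BG72] and needs no determinant.

**Lemma 5.3.** *In the first case of Lemma 2.2, $H$ is not $G^s$-hypoelliptic in $\Omega$ for any $s<2$.*

*Proof.* Put $F(x)=b(x)\zeta_0$. By the curve selection lemma [Łoj65], the zero set of $F$ contains a non-constant analytic arc starting at $0$. Choose a ball $B_\rho$ with closure in $U$ which the arc leaves. For large $\omega$, let $v$ solve
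$$-\Delta v+\omega^2|F|^2v=0\ \text{ in }B_\rho,\qquad v=1\ \text{ on }\partial B_\rho .$$
This is (2.1) with the real vector $\zeta=\omega\zeta_0$, and $0<v\le1$.

Let $C_0=\sup_{B_\rho}|F|$. For every unit vector $e$, the function $\exp(C_0\omega(x\cdot e-\rho))$ is a subsolution that is at most $1$ on $\partial B_\rho$. Hence $v(x)\ge\exp(-C_0\omega(\rho-|x|))$. In particular, $v\ge e^{-4C_0\sqrt\omega}$ at the first point of the arc with $|x|=\rho-4\omega^{-1/2}$.

Within distance $4\omega^{-1/2}$ of the arc, we have $\omega^2|F|^2\le C\omega$. So Harnack's inequality holds, with a constant independent of $\omega$, on the balls of radius $\omega^{-1/2}$ centred on the arc up to that point. A chain of $O(\sqrt\omega)$ such balls gives $v\ge e^{-C\sqrt\omega}$ for $|x|<\omega^{-1/2}$.

For a small cube $Q$ centred at $0$, we thus have $\|v\|_{L^2(Q)}\ge e^{-C\sqrt\omega}$ and $\|v\|_{L^2(2Q)}\le C$. This contradicts (2.3) if $s<2$. ∎

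In the second case, we magnify a neighbourhood of the zero of $\Phi$.

**Lemma 5.4.** *In the second case of Lemma 2.2, $H$ is not $G^s$-hypoelliptic in $\Omega$ for any $s<2$.*

*Proof.* Choose $Q$ so small that $\overline{2Q}\times\{z_0\}\subset\Omega$, that $A$ is invertible on $\overline{2Q}$, and that $0$ is the only zero of $\Phi$ there. Outside $2Q$, we redefine $A$ as $I$ and $\Phi$ as a constant unit vector. Given $s<2$, we fix $\beta>0$ with
$$(2+\beta)/s>1+\beta. \tag{5.2}$$

- We first select the scales. Let $\alpha=k-\frac14$. The function $\theta(\delta)=\varrho(\delta)\delta^{-\alpha}$ tends to infinity as $\delta\to0$. So we can pick $\delta_j\le1/j$ with $\theta(\delta_j)\le2\inf_{\delta\le1/j}\theta(\delta)$. Then
$$\varrho(r\delta_j)\ge\tfrac12r^\alpha\varrho(\delta_j)\quad\text{for }0<r\le1. \tag{5.3}$$

- Next we set
$$\tau_j=\delta_j^{-\beta},\qquad A_j(x)=A(\delta_jx),\qquad\Phi_j(x)=\delta_j^{-1}\Phi(\delta_jx).$$
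Let $L_0$ be a Lipschitz constant of $\Phi$ on $2Q$, and let $\ell=(2L_0\sqrt n)^{-1}$. We define $E_j$ as the union of the grid cubes of side $\ell$ that meet $\{|\Phi_j|\le\frac12\}$. The sets $\delta_jE_j$ shrink to the origin. For large $j$, they lie in $Q$, and $|\Phi_j|\le1$ on $E_j$. Along a subsequence, Definition 4.1 therefore holds with $q=2/\beta$.

- Since $|E_j|\le\delta_j^{-n}\varrho(\delta_j)$, the estimate (5.3) and weak convergence give
$$\nu(\{|\varphi|\le r\})\ge\limsup_{j\to\infty}\frac{\varrho(r\delta_j)}{\varrho(\delta_j)}\ge\tfrac12r^\alpha\quad\text{for }0<r\le\tfrac12 .$$
As $\alpha<k$, the measure $\nu$ has no bounded density near $0$. By Proposition 4.5 and Lemma 4.3, there are $\eta_j$ with $|\eta_j|<\varepsilon_0$ and non-zero null vectors $v_j$ of (4.1) satisfying (4.5).

- We return to the original variables by putting
$$\zeta_j=\delta_j^{-2-\beta}(\zeta_0+\delta_jR\eta_j),\qquad\tilde v_j(x)=v_j(x/\delta_j).$$
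By (2.2), we have $(b(x)\zeta_j)^2=\delta_j^{-2}\tau_j^2V_j(x/\delta_j,\eta_j)$ on $2Q$. So $\tilde v_j$ solves (2.1) there. Moreover, (4.5) gives $0<\|\tilde v_j\|_{L^2(2Q)}\le C\|\tilde v_j\|_{L^2(Q)}$.

These modes have frequency $|\zeta_j|\ge c\,\delta_j^{-2-\beta}$ and attenuation $|\operatorname{Im}\zeta_j|\le C\delta_j^{-1-\beta}$. If $H$ were $G^s$-hypoelliptic, (2.3) would give $\delta_j^{-(2+\beta)/s}\le C\delta_j^{-1-\beta}$. This contradicts (5.2) for large $j$. ∎

Together, the two lemmas give the classification.

**Theorem 5.5.** *For an operator $H$ of the form (1.1) and an open set $\Omega\subset U\times\mathbb R^N$, the following are equivalent.*

1. *The manifold $\Sigma$ is symplectic at every point over $\Omega$.*
2. *The operator $H$ is analytic hypoelliptic in $\Omega$.*
3. *The operator $H$ is $G^s$-hypoelliptic in $\Omega$ for some $s\in[1,2)$.*

*Proof.* The first statement implies the second by the theorem of Treves, Tartakoff and Métivier quoted in the introduction. The second is the case $s=1$ of the third. If the first fails, Lemmas 2.2, 5.3 and 5.4 show that the third fails. ∎

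*Remark.* Along a curve in $\Sigma$ that is symplectically orthogonal to $\Sigma$, the symplectic form degenerates. So Theorem 5.5 contains Treves' curve conjecture for the operators (1.1). In particular, the sub-Laplacian of a real analytic tube hypersurface is analytic hypoelliptic near a point if and only if the Levi form is non-degenerate there.

The threshold $2$ cannot be raised. The operator $-\partial_{x_1}^2-\partial_{x_2}^2-(\partial_y-x_1\partial_t)^2$ has a non-symplectic characteristic manifold and is $G^2$-hypoelliptic by [DZ73].

## Appendix A. Zeros of Holomorphic Functions with a Real Limit

The following form of the Yang–Lee argument is used in Proposition 4.5.

**Lemma A.1.** *Let $D_j$ be holomorphic on $\{\eta\in\mathbb C^k\mid|\eta|<\varepsilon_0\}$ with $\log|D_j|\le C\Lambda_j$, where $\Lambda_j>0$. Suppose that $\Lambda_j^{-1}\log|D_j|$ converges at the real points to a continuous function $w$ which is not real analytic in any neighbourhood of $0$. Let $0<\varepsilon<\varepsilon_0$.*

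*Then $D_j$ has a zero with $|\eta|<\varepsilon$ for all large $j$. If $k=1$, the number $n_j$ of these zeros satisfies*
$$0<\liminf_{j\to\infty} n_j/\Lambda_j\le\limsup_{j\to\infty} n_j/\Lambda_j<\infty.$$

*Proof.* Suppose that a subsequence has no zeros in $|\eta|<\varepsilon$. Then the functions $h_j=\Lambda_j^{-1}\log|D_j|$ are harmonic on this ball of $\mathbb R^{2k}$, uniformly bounded above, and bounded at $0$. By Harnack's inequality, a further subsequence converges locally uniformly to a harmonic function. Its restriction to the real points is $w$, so $w$ is real analytic near $0$. This is a contradiction.

Now let $k=1$. The upper bound follows from Jensen's formula, since $\log|D_j(0)|\ge-C\Lambda_j$ for large $j$.

For the lower bound, suppose that $n_j=o(\Lambda_j)$ along a subsequence. Let $B_j$ be the Blaschke product of the disc $|\eta|<\varepsilon$ formed with these zeros. The functions $h_j=\Lambda_j^{-1}\log|D_j/B_j|$ are harmonic in the disc. They are at most $C$ by the maximum principle, and they are bounded below at $0$. So a subsequence converges locally uniformly to a harmonic function $h$.

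The Blaschke factor of a zero $a$ has modulus between $|\eta-\operatorname{Re}a|/(2\varepsilon)$ and $1$ for real $\eta$. Hence
$$\int_{-\varepsilon}^\varepsilon\big|\log|B_j(\eta)|\big|\,d\eta\le Cn_j=o(\Lambda_j).$$
It follows that $w=h$ almost everywhere on $(-\varepsilon,\varepsilon)$, and thus everywhere by continuity. This is the same contradiction. ∎

## Appendix B. Ellipticity of the Limiting Kernel

It remains to check that convolution with the function $G$ from (4.6) preserves singularities.

**Lemma B.1.** *The function $G$ is bounded, continuous and integrable on $\mathbb R^k$. If $\nu$ is a compactly supported finite measure and $G*\nu$ is smooth near $0$, then $\nu$ has a smooth density near $0$.*

*Proof.* Let $\gamma(t)=e^{-t}\sum_{i\ge p}t^i/i!$. Then $\gamma'(t)=e^{-t}t^{p-1}/(p-1)!$. So $\gamma$ is increasing, $0<\gamma(t)\le\min(1,t^p)$, and all derivatives $(t\partial_t)^i\gamma$ are bounded. Termwise integration gives $f(a)=\int_0^\infty e^{-ta}\gamma(t)\,dt/t$, and therefore
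$$G(\eta)=\int_0^\infty(4\pi t)^{-n/2}e^{-t|\eta|^2}\gamma(t)\,\frac{dt}t .$$
Since $p>(n+k)/2$, this proves the first statement.

Taking the Fourier transform and substituting $t=|y|^2\sigma$, we obtain
$$\hat G(y)=c\,|y|^{-n-k}\int_0^\infty\sigma^{-(n+k)/2}e^{-1/(4\sigma)}\gamma(|y|^2\sigma)\,\frac{d\sigma}\sigma\qquad\text{for }y\ne0,$$
with $c>0$. By the properties of $\gamma$, we have for $|y|\ge1$ and all multi-indices $\alpha$
$$\hat G(y)\ge c|y|^{-n-k},\qquad|\partial^\alpha\hat G(y)|\le C_\alpha|y|^{-n-k-|\alpha|}.$$

Let $\psi\in C_c^\infty(\mathbb R^k)$ equal $1$ on the unit ball. Then $(1-\psi)/\hat G$ is a symbol of order $n+k$. Its inverse Fourier transform $S$ is smooth away from $0$ and decays rapidly at infinity, together with all its derivatives. We have
$$\nu=\check\psi*\nu+S*(G*\nu).$$
The first term is smooth. The second is smooth near $0$, because $G*\nu$ is bounded and is smooth near $0$. ∎
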